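# A sharp half-Noether inequality for fillings of contact 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stipsicz and Li–Mak proved that $2\chi+3\sigma$ is bounded below on the Stein, respectively minimal strong, fillings of any contact 3-manifold. We extend this to all minimal weak fillings. For exact fillings we prove the stronger inequality $2\chi+3\sigma\ge \chi/11-C$, and we show that $1/11$ is optimal, even for Stein fillings. The proof computes the leading coefficient of the Donaldson series of a symplectic 4-manifold and then bounds its denominator.

## 1. Results

Contact 3-manifolds are closed, connected and cooriented. A filling is *minimal* if it contains no symplectic sphere of square $-1$. The classes of fillings are nested:
$$\text{Stein}\subset\text{exact}\subset\text{minimal strong}\subset\text{minimal weak}.$$

**Previous results.** Stipsicz [St] showed that $2\chi+3\sigma$ is bounded below on the Stein fillings of any $(Y,\xi)$. Li and Mak [LM] extended this to minimal strong fillings, with a bound computable from a cap. To my knowledge this is still the best inequality valid for all $(Y,\xi)$. Under additional hypotheses on $(Y,\xi)$, both $\chi$ and $\sigma$ are bounded [LMY, LW, Lin], but this fails in general [BV].

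**Theorem A.** *For every $(Y,\xi)$ there is a constant $C$, computable from a cap, such that:*

1. *every minimal **weak** filling $N$ satisfies $2\chi(N)+3\sigma(N)\ge -C$;*
2. *every exact filling $N$ satisfies*
$$2\chi(N)+3\sigma(N)\ \ge\ \tfrac1{11}\chi(N)-C .$$

Since $11(2\chi+3\sigma)-\chi=3(7\chi+11\sigma)$, part 2 says that $7\chi+11\sigma$ is bounded below. The explicit bounds are (1) and (5) below. Part 1 contains the Li–Mak theorem. Part 2 is the main result. In both parts the coefficient of $\chi$ on the right is best possible.

**Theorem B.**

1. *Some contact circle bundle over the genus two surface has a sequence of Stein fillings with $\chi\to\infty$ and $2\chi+3\sigma=\chi/11+O(1)$.*
2. *Some contact 3-manifold has a sequence of minimal strong fillings with $\chi\to\infty$ and $2\chi+3\sigma=1$.*

Stipsicz conjectured that the Stein fillings of a fixed $(Y,\xi)$ realize finitely many triples $(b_1,\chi,\sigma)$. This is false [BV], but it becomes true once $2\chi+3\sigma$ is bounded above.

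**Corollary C.** *For every $(Y,\xi)$ and every $c$, the Stein fillings with $2\chi+3\sigma\le c$ realize finitely many triples $(b_1,\chi,\sigma)$. So do the Stein fillings with torsion first Chern class.*

*Proof.* A Stein filling has $b_1\le b_1(Y)$ and $b_3=0$, so Theorem A(2) bounds $b_2$. If $c_1$ is torsion, then $2\chi+3\sigma=-\theta(\xi)$, where $\theta$ is Gompf's plane field invariant [Go]. ∎

Theorem A(2) comes from a result on closed manifolds. Write $K^2=2\chi+3\sigma$ and $\chi_h=(\chi+\sigma)/4$, and let $\mathbb D^w_X$ be the Donaldson series (see §3).

**Theorem D.** *Let $(X,\omega)$ be a closed symplectic 4-manifold of Donaldson simple type with $b^+>1$. Suppose $[\omega]$ is dual to $h\in H_2(X;\mathbb Z)$, and put $\ell=K_X\cdot h$. Then*
$$\lim_{t\to+\infty}e^{-\ell t-h^2t^2/2}\,\mathbb D^0_X(th)=\pm2^{\,2+K^2-\chi_h}.$$
*If moreover $h$ is represented by a connected surface $S$ for which $H_1(S;\mathbb Q)\to H_1(X;\mathbb Q)$ is zero, then*
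$$K^2\ge\chi_h-2\ell-6.$$

**Related ideas.** The value of this limit is predicted by Witten's conjecture [Wi]. Its nonvanishing for $b_1=0$ is due to Kronheimer–Mrowka and Sivek (see [Si]), who also use Lefschetz fibrations. Mariño, Moore and Peradze [MMP] conjectured a vanishing property of Seiberg–Witten invariants that bounds $\chi_h-K^2$ in terms of the number of basic classes. Both conjectures are treated for projective surfaces in [GNY], and are derived for $b_1=0$ from the SO(3)-monopole cobordism formula in [FL]. We use none of these results, and we allow $b_1>0$. The examples in Theorem B(1) were suggested by the closed manifolds with $K^2=\chi_h-3$ obtained by rational blowdown in [FS2].

## 2. Caps and weak fillings

**Lemma 1.** *Every $(Y,\xi)$ has a strong concave cap $(P,\omega_P)$, with boundary contact form $\alpha$, such that:*

- *$b_1(P)=0$ and $b^+(P)\ge2$;*
- *$P$ contains a square-zero torus meeting some closed surface once;*
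- *$[(\omega_P,\alpha)]\in H^2(P,Y;\mathbb R)$ is dual to a class $h\in H_2(P;\mathbb Z)$.*

*Proof.* In a Darboux ball, attach Weinstein handles along a right-handed trefoil with $tb=1$ and its meridian with $tb=-1$. The resulting cobordism contains the Gompf nucleus $N_2$, which has $b^+=1$ and contains the required torus. By [EMM], the new boundary has a simply connected cap containing another $N_2$. The union has the first two properties. Add a small closed form supported in the interior to make the relative class rational, and rescale. ∎

Fix such a cap and put $\ell=K_P\cdot h$.

We use the following standard consequences of work of Taubes and McDuff [Ta, MS]. Let $(X,\Omega)$ be closed symplectic with $b^+>1$.

- Its exceptional classes $E_1,\dots,E_L$ are pairwise orthogonal and depend only on the deformation class of $\Omega$.
- Each is represented by an embedded $J$-sphere for generic tame $J$.
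- The class $K_0=K_X-\sum E_i$ satisfies $K_0^2\ge0$ and $K_0\cdot[\Omega]\ge0$.

**Proof of Theorem A(1).** Let $(N,\omega)$ be a minimal weak filling and put $\omega_Y=\omega|_{TY}$. By the neighbourhood theorem for hypersurfaces, $\omega=\omega_Y+d(s\alpha)$ on a collar $(-\epsilon,0]\times Y$. Set
$$X=N\cup([0,1]\times Y)\cup P,$$
and extend $\omega_P$ over the cylinder by $d(s\alpha)$. Since $H^3(P,Y;\mathbb R)=H_1(P;\mathbb R)=0$, the form $\omega_Y$ extends from the cylinder to a closed form $\eta$ on $P$.

Choose a nondecreasing function $\psi$ with $\psi=0$ near $0$ and $\psi(s)=s$ for $s\ge1/4$. On the three pieces of $X$ define $\Omega_T$ to be
$$\omega,\qquad \omega_Y+d\big((s+T\psi)\alpha\big),\qquad \eta+(1+T)\omega_P .$$
The middle form is symplectic for $T\geq 0$, because $\omega_Y$ and $d\alpha$ are both positive on $\xi$. The last is symplectic for large $T$. Moreover $[\Omega_T]=[\Omega_0]+T\,\mathrm{PD}(h)$. Letting $T\to\infty$ gives
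$$K_0\cdot h\ge0,\qquad E_i\cdot h\ge0.$$

We claim that $E_i\cdot h\ge1$. Suppose instead that $E_i\cdot h=0$, so that the $\Omega_T$-area of $E_i$ is independent of $T$.

On $Q=([\frac14,1]\times Y)\cup P$, fix an $\omega_P$-compatible $J$ preserving $\xi$ on the cylinder. For large $T$ we have $\Omega_T(v,Jv)\ge\frac T2\omega_P(v,Jv)$ on $Q$. Extend $J$ to an $\Omega_T$-tame structure $J_T$ on $X$ preserving $\xi$ on all of $[0,1]\times Y$. This is possible because the tame complex structures preserving a given symplectic plane form a contractible space. Every level $\{s\}\times Y$ is then strictly pseudoconvex.

Apply the monotonicity lemma in the fixed manifold $(Q,\omega_P,J)$. It shows that a nonconstant closed $J_T$-curve meeting $([\frac12,1]\times Y)\cup P$ has $\Omega_T$-area at least $cT$, with $c>0$ independent of $T$. So for large $T$, every stable $J_T$-curve in class $E_i$ avoids this region. By pseudoconvexity it lies in the interior of $N$. By Gromov compactness, so does the embedded sphere in class $E_i$ for a generic structure close to $J_T$. This contradicts minimality and proves the claim.

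Hence $L\le\sum E_i\cdot h\le\ell$, and $K_X^2=K_0^2-L\ge-\ell$. By additivity of $\chi$ and $\sigma$,
$$(2\chi+3\sigma)(N)\ge-\ell-(2\chi+3\sigma)(P).\tag{1}$$
∎

## 3. The leading coefficient of a Lefschetz fibration

### 3.1. Results from Donaldson theory

Let $X$ be closed with $b^+>1$. We use the invariants $D_X^w$ of [KM1], defined with the determinant-one gauge group, and we ignore overall signs. Let $x$ be the point class and set
$$\mathbb D_X^w(th)=D_X^w\big((1+\tfrac x2)e^{th}\big),\qquad \Phi_{X,h}(t)=e^{-h^2t^2/2}\,\mathbb D^0_X(th),$$
for $h\in H_2(X;\mathbb Z)$. *Simple type* means that $D^w_X((x^2-4)z)=0$ for all $w$ and $z$.

**(D1) Parity and integrality** [DK, KM1]. The series $\mathbb D^0_X(th)$ is even or odd, and all derivatives of $16\,\mathbb D^0_X(th)$ at $t=0$ are integers.

Parity follows from the dimension formula. For integrality, recall that $D^0_X(z)=\pm D^E_{X\#\overline{\mathbb{CP}}^2}(Ez)$. The right side is computed by counting points in cut-down moduli spaces, and $\mu(h)$, $2\mu(E)$, $4\mu(x)$ have integral geometric representatives. Thus $2D^0_X(h^j)$ and $8D^0_X(xh^j)$ are integers.

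**(D2) Blow-up formula** [FS1]. Let $X$ have simple type and let $\nu=h^2>0$. Then $Z=X\#\nu\overline{\mathbb{CP}}^2$ has simple type, and for $F=h-\sum E_i$,
$$\mathbb D^{E_1}_Z(tF)=\pm\,\Phi_{X,h}(t)\,\sinh t\,\cosh^{\nu-1}t.\tag{2}$$

**(D3) Elliptic surfaces** [KM1, FS2]. For $n\ge2$, the surface $E(n)$ has simple type and $\Phi_{E(n),h}(t)=\pm\sinh^{n-2}((f\cdot h)t)$, where $f$ is the fibre class.

**(D4) Tori.** If $X$ contains a square-zero torus pairing oddly with an integral class, then $X$ has simple type [Mu2, Proposition 7.3; Mu3, Theorem 5].

**(D5) Structure.** Let $X$ have simple type, with $b_1$ arbitrary.

- (a) $\Phi_{X,h}$ is a finite sum $\sum p_j(t)e^{jt}$, with polynomials $p_j$ and integers $j\equiv h^2\pmod2$ [Mu3, Theorem 6].
- (b) Let $S\subset X$ be a connected square-zero surface of positive genus, with $w\cdot S$ odd and with $H_1(S;\mathbb Q)\to H_1(X;\mathbb Q)$ zero. Then $\mathbb D^w_X(tS)$ is a sum of exponentials $e^{jt}$ with constant coefficients.

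Part (b) expresses the semisimplicity of the Floer ring of $S^1\times S$ modulo $x^2-4$ and $H_1(S)$ [Mu2, Theorem 5.9]. It is derived in [Mu3, Lemma 11]. That lemma assumes that all of $H_1(X)$ acts trivially, but its proof uses only the classes from $H_1(S)$.

**(D6) Gluing** [Do2; Mu1; KM2, §7]. Let $F$ have genus $g\ge2$. Let $V$ be the instanton homology over $\mathbb C$ of $S^1\times F$, with $w$ dual to $S^1$. If $X=U\cup U'$ is split along $S^1\times F$, there are relative invariants $\rho(U)\in V$ and $\rho(U')\in V^*$ such that
$$D_X^w(x^iF^j)=\langle\mu(x)^i\mu(F)^j\rho(U),\rho(U')\rangle .$$
The generalized $(2g-2)$-eigenspace of $\mu(F)$ is one-dimensional, and $\mu(x)=2$ on it. All other eigenvalues of $\mu(F)$ have smaller real part.

### 3.2. The computation

Fix $g=12q+1$ with $q\ge4$. Let $\mathcal L$ be the class of genus $g$ Lefschetz fibrations $Z\to S^2$ with nonseparating vanishing cycles and a chosen section $s$. Let $\mathcal L^+\subset\mathcal L$ consist of those with $b^+>1$.

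In this subsection $Z_1\# Z_2$ denotes any fibre sum matching the sections. It lies in $\mathcal L^+$ whenever $Z_1$ does. Indeed, the complement of a fibre and the section in $Z_1$ embeds in the corresponding complement in $Z_1\#Z_2$.

We need Auroux's stable classification [Au, Theorem 2]:

> There is $Z^0\in\mathcal L$ such that, if $Z,Z'\in\mathcal L$ have the same $\chi$, $\sigma$ and $s^2$, then $Z\#nZ^0\cong Z'\#nZ^0$ for all large $n$.

The isomorphism respects sections, since it comes from a Hurwitz equivalence in the mapping class group of the fibre with one boundary component.

For $Z\in\mathcal L^+$ with fibre $F$, (D6) shows that the limit
$$A(Z)=\lim_{t\to+\infty}e^{-(2g-2)t}\,\big|\mathbb D_Z^{s}(tF)\big|$$
exists. No simple type assumption is needed here.

**Proposition 2.** *$A(Z)=2^{\,2+K^2-\chi_h}$ for every $Z\in\mathcal L^+$.*

*Proof.* **Step 1: four examples.** Take a Weierstrass surface $E(n)$, $n\ge2$, with irreducible fibres and section $s_0$. For $r\ge3$ and $j\ge1$, the class $H=rs_0+(rn+j)f$ is very ample. Indeed, $rs_0$ is relatively very ample, with direct image $\mathcal O\oplus\mathcal O(-2n)\oplus\mathcal O(-3n)\oplus\dots\oplus\mathcal O(-rn)$.

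By adjunction, a generic pencil in $|H|$ has genus $1+r(r+1)n/2+r(j-1)$. This equals $g$ for
$$(r,n,j)=(3,2,4q-3),\quad(3,2q,1),\quad(4,4,3q-9).$$
By Lefschetz theory, the vanishing cycles are conjugate and span $H_1(F)$, so they are nonseparating.

Blow up the $H^2$ base points and take an exceptional section. This gives three members of $\mathcal L^+$. In the second, $H\cdot s_0=1$, so $s_0$ is another section, of square $-2q$. This gives a fourth member.

By (2) and (D3), the first three have
$$A=2^{2-n-H^2}=2^{2+K^2-\chi_h}.$$
So does the fourth. Its total space is simply connected and of simple type, so changing $w$ only changes the signs of the coefficients of the basic classes [KM1]. Exactly one basic class, $(n-2)f+\sum E_i$, has value $2g-2$ on $F$.

In the coordinates $(\chi_h-2,\ K^2+2g-2,\ s^2)$, the four examples are
$$(0,0,-1),\quad(2q-2,6q-6,-1),\quad(2,8,-1),\quad(2q-2,6q-6,-2q).\tag{3}$$
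These points are affinely independent.

**Step 2: multiplicativity.** Let $\pi$ be the spectral projection of $V$ onto the top eigenspace of $\mu(F)$. By (D6),
$$A(U\cup U')=2\,|\langle\pi\rho(U),\rho(U')\rangle|.$$
Write $Z_1=U\cup B'$ and $Z_2=B\cup U'$, where $B$ and $B'$ are copies of $D^2\times F$, so that $Z_1\#Z_2=U\cup U'$. Since $\pi$ has rank one,
$$A(Z_1)A(Z_2)=c_g\,A(Z_1\#Z_2)\qquad(Z_1,Z_2\in\mathcal L^+),\tag{4}$$
where $c_g=2|\langle\pi\rho(B),\rho(B')\rangle|$ depends only on $g$. Step 1 shows that $c_g>0$.

**Step 3: nonvanishing.** Let $Z\in\mathcal L^+$ have monodromy relation $t_{c_1}\cdots t_{c_m}=1$ in the pointed mapping class group. Let $Z_*$ be one of the examples. All nonseparating twists are conjugate, so for each $i$ the fibration $Z_*$ is described by a positive relation $t_{c_i}W_i=1$.

The relation
$$t_{c_1}\cdots t_{c_m}W_m\cdots W_1=1$$
arises by inserting these relations successively into one another. It therefore describes a fibre sum of $m$ copies of $Z_*$. It also describes $Z\#Z'$, where $Z'\in\mathcal L$ is given by $W_m\cdots W_1=1$. By (4), $A(Z\#(Z'\#Z_*))>0$. Applying (4) again gives $A(Z)>0$.

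**Step 4: conclusion.** Both $v(Z)=\log_2(A(Z)/c_g)$ and
$$\iota(Z)=(K^2+8g-8,\ \chi_h+g-1,\ s^2)\in\mathbb Z^3$$
are additive under fibre sums. If $\iota(Z)=\iota(Z')$, Auroux's theorem gives $Z\#R\cong Z'\#R$ with $R=nZ^0\#Z_*\in\mathcal L^+$. Hence $v(Z)=v(Z')$.

So $v$ descends to an additive function on a subsemigroup of $\mathbb Z^3$, and such a function extends to a linear one. Therefore $\log_2A-(2+K^2-\chi_h)$ is an affine function of $(K^2,\chi_h,s^2)$. It vanishes at the points (3), so it vanishes identically. ∎

## 4. Proofs of Theorems D and A(2)

**Proof of Theorem D.** An integral symplectic 4-manifold has Lefschetz pencils of arbitrarily large degree with symplectic fibres [Do1], all of them irreducible [Sm, §3]. Apply this to $24\omega$. We get a pencil with fibre class $kh$, where $k$ is large and divisible by $24$.

Put $\nu=k^2h^2$. The genus satisfies $2g-2=\nu+k\ell$, so $g=12q+1$ with $q\ge4$. Blow up the $\nu$ base points to get $Z\in\mathcal L^+$, with section $E_1$. Write $\Phi=\Phi_{X,h}$, so that $\Phi_{X,kh}(t)=\Phi(kt)$. By Proposition 2 and (2),
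$$2^{\,2+K_X^2-\nu-\chi_h(X)}=A(Z)=2^{-\nu}\lim_{t\to+\infty}e^{-k\ell t}\,|\Phi(kt)|.$$
This is the first assertion.

Now let $S$ be as in the statement. Adding a trivial handle, we may assume it has positive genus. Blow up $h^2$ points of $S$ and apply (D5b) to the proper transform. By (2), the function $\Phi(t)\sinh t\,\cosh^{h^2-1}t$ lies in $\mathbb C[e^{\pm t}]$.

By (D5a), $\Phi$ is a polynomial in $t$ over the integral domain $\mathbb C[e^{\pm t}]$. It must therefore have degree zero in $t$. Combining this with the first assertion, the parity in (D1), and $\ell\equiv h^2\pmod 2$, we find that $\ell\ge0$ and
$$\Phi(t)=\sum_{i=0}^{\ell}a_ie^{(\ell-2i)t},\qquad a_0=\pm2^{\,2+K^2-\chi_h}.$$

The derivatives of $e^{-h^2t^2/2}$ at $0$ are integers. By (D1), so are those of $16\Phi$. Hence
$$\prod_{i=1}^{\ell}\Big(\frac d{dt}-\ell+2i\Big)(16\Phi)\Big|_{t=0}=16\cdot2^\ell\,\ell!\;a_0$$
is an integer. The 2-adic valuation of $\ell!$ is at most $\ell$. Thus
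$$4+2\ell+(2+K^2-\chi_h)\ge0.\qquad∎$$

**Proof of Theorem A(2).** Let $N$ be an exact filling. Scale down its Liouville form and attach a piece of the symplectization, so that the boundary contact form is $\alpha$. Glue on the cap $P$ of Lemma 1.

The resulting closed manifold $X$ has $b^+>1$ and, by (D4), simple type. Since $\alpha$ extends to a primitive on $N$, the symplectic class of $X$ is dual to $h$. Represent $h$ by a connected surface in $P$. As $b_1(P)=0$, Theorem D applies, with $K_X\cdot h=\ell$. Since $4(K^2-\chi_h)=7\chi+11\sigma$, additivity gives
$$(7\chi+11\sigma)(N)\ge-8\ell-24-(7\chi+11\sigma)(P).\tag{5}$$
∎

## 5. Sharpness

Let $\Sigma$ be a torus with one boundary component $\delta$, and let $a,b\subset\Sigma$ be curves meeting once. Right-handed Dehn twists satisfy $t_\delta=(t_at_b)^6$, and $t_\delta$ is central.

### 5.1. Building blocks

**Layers.** Fix a basis $(f,c)$ of $H_1(T^2)$. A path of translation-invariant 1-forms on $T^2$ defines a 1-form $\alpha$ on $I\times T^2$. Record it by the plane curve $\gamma=(\int_f\alpha,\int_c\alpha)$. With the appropriate orientation, $\alpha$ is a positive contact form exactly when $\gamma$ turns counterclockwise about the origin.

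We call this a *layer*. Its contact structure depends only on the end directions of $\gamma$ and the total angle. Corners of broken lines are always rounded.

Suppose $\gamma(t_0)$ is a positive multiple of a primitive integer vector $v$. Then $\{t_0\}\times T^2$ is foliated by Legendrian circles. Legendrian surgery on one of them cuts along this torus and reglues by a Dehn twist [DG]. The result is again a layer. In the basis coming from the initial end, $\gamma|_{t\ge t_0}$ is replaced by $S_v\gamma$, where
$$S_v(u)=u+\det(v,u)\,v.$$
This is the sign that decreases the angle, as in the surgery from tight $S^1\times S^2$ to tight $S^3$.

**Mapping tori.** Let $\Pi$ be a pair of pants. Give $\Pi\times S^1$ the contact form $d\theta+\lambda$, where $\theta\in\mathbb R/\mathbb Z$ and $d\lambda>0$. On the $i$-th boundary torus, let $f_i$ be the circle fibre and $c_i$ the oriented boundary of $\Pi$. The periods $p_i=\int_{c_i}\lambda$ can be any triple with positive sum. We take the $i$-th collar to be the layer $(1,y)$, with $y$ increasing to $p_i$.

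For $p_1,p_2<0$ and $n\in\mathbb Z$, define $M_n(p_1,p_2,p_3)$ by joining the first boundary torus to the second with the layer
$$(1,p_1)\to(1,0)\to(1-np_2,\,-p_2),$$
written in the basis $(f_1,c_1)$. The far end is attached by
$$c_2=-c_1,\qquad f_2=f_1-nc_1.\tag{6}$$

The surfaces $(\Pi\times\{\theta\})\cup(I\times c_1)\cong\Sigma$ are the pages of a fibration over the circle. The form $d\alpha$ is positive on them, because the second coordinate of the layer increases. The monodromy is $t_a^n$ with $a=c_1$, since Legendrian surgery on $a$, at $v=(1,0)$, turns $M_n$ into $M_{n+1}$. The boundary torus has basis $(f,\delta)=(f_3,c_3)$.

### 5.2. Proof of Theorem B(1)

Let $W$ be the $\Sigma$-bundle over an annulus with monodromy $t_a$. It has $\chi(W)=0$. By [BV, LVW], $W$ is Stein, and its contact boundary is supported by the induced spinal open book. This means that the contact structure is defined, up to isotopy, by any contact form with $d\alpha>0$ on the pages and with Reeb field positively tangent to the $\delta$-circles on the spine $\delta\times\text{annulus}$.

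Therefore
$$\partial W=M_{-1}(-1,-2,4)\ \cup\ \text{neck}\ \cup\ M_1(-1,-2,4).$$
In the boundary basis $(f,\delta)$ of the first piece, the neck is the layer
$$(1,4)\to(1,5)\to(-1,5)\to(-1,4).$$
The boundary basis of the last piece is $(-f,\delta)$.

Fix $k\ge6$. We attach Weinstein 2-handles to $W$ in three steps.

**Step 1: one handle turns $M_{-1}$ into $M_k$.** The layer inside $M_{-1}$ is $(1,-1)\to(1,0)\to(-1,2)$. It crosses the direction $v=(1,k)$. Do Legendrian surgery there.

Consider a covector at the far end with old coordinates $(x,y)$. By (6), its values on $f_2$ and $c_2$ are $x+y$ and $-y$. After surgery, its values on $f_1$ and $c_1$ are
$$S_v(x,y)=\big(x+(y-kx),\ y+k(y-kx)\big).$$
Put
$$c_1'=c_1-(k+1)f_1,\qquad c_2'=c_2+f_2,\qquad c_3'=c_3+kf_3.$$
The fibre coefficients sum to zero, so these curves bound a new section of $\Pi\times S^1\to\Pi$. Its periods are $(-k-2,-1,k+4)$.

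The covector has values $-x$ on $c_1'$ and $x$ on $c_2'$. Hence
$$c_2'=-c_1',\qquad f_2=f_1-kc_1',$$
which is (6) with $n=k$. The surgered layer turns by less than $\pi$ on each side of $v$. It thus has the same endpoints as the model layer, and both have total angle in $(0,2\pi)$. So the first piece is now $M_k(-k-2,-1,k+4)$, and its new pages have boundary
$$\delta'=\delta+kf.$$

**Step 2: handles on pages.** For $m\ge n\ge0$, the class $t_a^{-n}t_\delta^m=(t_a^{-1}t_\delta)^nt_\delta^{m-n}$ is a product of $12m-n$ right-handed twists about nonseparating curves. By Legendrian realization [Ho], we can realize these curves near successive pages of $M_n$, with contact framing equal to the page framing.

Surgery on them changes the monodromy to $t_\delta^m$. Smoothly, the piece becomes $\Sigma\times S^1$. By rule (6) applied to a collar of $\delta$, its circle factor has class $f+m\delta$ in the boundary basis of the piece.

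Do this with $(n,m)=(k,k+3)$ in the first piece and with $(n,m)=(1,1)$ in the last. Both become copies of $\Sigma\times S^1$. Their page boundaries and circle factors are
$$\delta'=\delta+kf,\quad f'=f+(k+3)\delta'\qquad\text{at the near end of the neck,}$$
$$\delta''=\delta,\quad f''=\delta-f\qquad\text{at the far end.}$$

**Step 3: one handle in the neck.** The neck crosses the direction $v=(-1,k+1)$. Do Legendrian surgery there. A covector with values $(x,y)$ on $(f,\delta)$ at the far end now has values
$$S_v(x,y)=\big((k+2)x+y,\ -(k+1)^2x-ky\big)$$
at the near end. Its values on $\delta'$ and $f'$ are therefore $-x$ and $y-x$. So the two copies of $\Sigma\times S^1$ are glued by
$$f'=f'',\qquad\delta'+\delta''=f''.$$

This gluing is independent of $k$. We have thus built Stein domains $N_k$ whose oriented boundary is one fixed circle bundle $Y$ over the genus two surface.

**Characteristic numbers.** Counting handles gives
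$$\chi(N_k)=1+(11k+36)+11+1=11k+49.$$

The $11k+36$ handles attached to the first piece in Step 2, together with a thickened page, form a Lefschetz fibration $L_k\subset N_k$ over the disc. We have $b_2(L_k)=11k+O(1)$. The radical of its intersection form has rank at most $b_1(\partial L_k)\le2$.

Adding $k$ vanishing cycles equal to $a$ and capping off embeds $L_k$ in $E(k+3)$. There it is disjoint from a negative definite chain of $k-1$ spheres of square $-2$. The chain and $L_k$ together carry a nondegenerate subspace of bounded codimension in $H_2(E(k+3);\mathbb Q)$. This space has rank $12k+34$ and signature $-8k-24$. Hence $\sigma(L_k)=-7k+O(1)$.

Since $b_2(N_k)=11k+O(1)$ as well, it follows that $\sigma(N_k)=-7k+O(1)$. Thus $(7\chi+11\sigma)(N_k)$ is bounded.

**The contact structure.** Stein fillable contact structures are tight and have zero Giroux torsion [Ga]. A closed 3-manifold carries only finitely many such structures up to diffeomorphism [CGH, Théorème 6]. So infinitely many of the $N_k$ fill the same contact structure on $Y$. ∎

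### 5.3. Proof of Theorem B(2)

This is a standard fibre sum construction. Give $T^4=\mathbb R^4/\mathbb Z^4$ the symplectic form $dx_1\wedge dx_2+dx_3\wedge dx_4+dx_1\wedge dx_3$. Smooth the positive intersection of the symplectic tori $\{x_3=x_4=0\}$ and $\{x_1=x_2=0\}$. This gives a symplectic genus two surface $S$ with $S^2=2$, disjoint from the symplectic torus $\{x_2=x_4=\frac12\}$.

Take the symplectic sum with $E(n)$, $n\ge2$, along this last torus and a fibre. The sum is minimal [Us] and has $(\chi,\sigma)=(12n,-8n)$. Since $S^2>0$, the surface $S$ has a concave neighbourhood, which we choose independently of $n$. Its complement is a minimal strong filling of a fixed contact manifold, with $\chi=12n+2$ and $\sigma=-8n-1$. Hence $2\chi+3\sigma=1$. ∎
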